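# Optimal stable systolic constants from flat tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bangert, Katz, Shnider and Weinberger that the optimal stable systolic ratio of the quaternionic projective plane is 14. This follows from an exact formula for the least volume compatible with comass bounds on cohomology classes of degree at least two. We also prove that stable systolic category equals rational cup-length for every closed orientable manifold. Finally, we show that the optimal stable 2-systolic ratio of an indefinite four-manifold grows linearly with its second Betti number.

## 1. Introduction

Throughout, $M$ is a closed, connected, oriented smooth $n$-manifold. The *comass* $\|\phi\|$ of a $k$-form is its largest value on an orthonormal $k$-tuple. For $a\in H^k(M;\mathbb R)$, let $\|a\|_g$ be the infimum of the comasses of its representatives. The dual norm on homology is the stable norm [F].

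The *stable systole* $s_k(g)$ is the least stable norm of a nonzero element of the integer lattice in $H_k(M;\mathbb R)$. It is $+\infty$ if $b_k=0$. Put
$$
\mathrm{SR}_k(M)=\sup_g\frac{s_k(g)^{n/k}}{\operatorname{vol}g},\qquad
\mathrm{SR}_{p,q}(M)=\sup_g\frac{s_p(g)s_q(g)}{\operatorname{vol}g}\quad(p+q=n).
$$

### Previous results

Gromov proved that a nonzero top-degree product of classes of degrees $k_1,\dots,k_m$ forces
$$s_{k_1}\cdots s_{k_m}\le C(M)\operatorname{vol}\tag{1}$$
[G1, 7.4.C], and that $\mathrm{SR}_2(\mathbb{CP}^m)=m!$ [G2, 4.36]. We address the following problems.

* **The quaternionic plane.** Bangert, Katz, Shnider and Weinberger [BKSW] proved $6\le \mathrm{SR}_4(\mathbb{HP}^2)=\mathrm{SR}_4(\mathbb{CP}^4)\le14$. They conjectured the value 14, and proved it assuming that a manifold with holonomy $\mathrm{Spin}(7)$ and $b_4=1$ exists.
* **Other sharp constants.** Upper bounds appear in [He, BK1, HK, Ku]. For $S^2\times S^2$, the round product, with ratio 1, is expected to be optimal in [Ku].
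* **The converse of (1).** For equal degrees it is due to Babenko [Ba] and Brunnbauer [Br]. The largest $m$ for which some inequality (1) holds is the *stable systolic category*. Dranishnikov and Rudyak [DR] proved that it equals the rational cup-length in dimension at most 4, and for simply connected manifolds of dimension at most 7. They expected the two to differ in general.
* **Dependence on Betti numbers.** Croke and Katz [CK, §5] asked whether $\mathrm{SR}_2$ is bounded over all four-manifolds; see also [Ka, Question 1.5]. For the squared conformal systole, a lower bound of order $\sqrt{b_2}$ is known for odd forms with $b_2^+=1$ [Ka, Ham]. It gives no lower bound for $\mathrm{SR}_2$. It is shown in [BKSW] that $\mathrm{SR}_2(\#^b\mathbb{CP}^2)\le2$, and asked whether this ratio tends to zero as $b\to\infty$.

### New results

**Theorem 1.** $\mathrm{SR}_4(\mathbb{HP}^2)=\mathrm{SR}_4(\mathbb{CP}^4)=14$. No smooth metric on either manifold attains this value.

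To state the general formula, let $a=(a_1,\dots,a_r)$ be real cohomology classes of degrees $k_i$, not necessarily linearly independent. Define
$$V(M,a)=\inf\{\operatorname{vol}g:\ \|a_i\|_g\le1\text{ for all }i\}.$$
Let $\mathcal A$ be the degree-$n$ part of the free graded-commutative real algebra on generators $x_i$ of degrees $k_i$. The tuple $a$ defines $\mu_a\in\mathcal A^*$ by $\mu_a(P)=\langle P(a),[M]\rangle$. A tuple $\phi$ of constant forms of the same degrees on $\mathbb R^n$ defines $\mu_\phi(P)=*P(\phi)$. Set
$$B=\operatorname{conv}\{\mu_\phi:\ \|\phi_i\|\le1\text{ for all }i\}.$$

**Theorem 2.** Suppose $n\ge3$ and $2\le k_i\le n$. Then $B$ is the unit ball of a norm on $\mathcal A^*$, and
$$V(M,a)=\|\mu_a\|_B.$$

**Corollary 3.**

(a) $\mathrm{SR}_2(S^2\times S^2)=2$, $\ \mathrm{SR}_3(S^3\times S^3)=8/\sqrt3$, and $\mathrm{SR}_4(S^4\times S^4)=14$.

(b) Suppose $n=mk$ with $m,k\ge2$, that $b_k(M)=1$, and that an integral generator $a$ has $a^m\ne0$. Then
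$$\mathrm{SR}_k(M)=\frac{\max\{*(\phi^m):\phi\in\Lambda^k(\mathbb R^n)^*,\ \|\phi\|\le1\}}{|\langle a^m,[M]\rangle|}.$$

Part (b) covers all quaternionic projective spaces of dimension at least 8 and the Cayley plane. Among these, we evaluate the finite-dimensional maximum only for $\mathbb{HP}^2$.

Let $\mathcal T(M)$ be the set of vectors $(d_1,\dots,d_n)$ such that some nonzero product in $H^n(M;\mathbb R)$ has exactly $d_k$ factors of degree $k$ for each $k$.

**Theorem 4.** There is a constant $C(M)$ such that, for all $t_1,\dots,t_n>0$, some metric satisfies
$$s_k\ge t_k\ \text{ for all }k,\qquad \operatorname{vol}\le C(M)\max_{d\in\mathcal T(M)}\prod_k t_k^{d_k}.$$
Consequently, let $e_k\ge0$, with $e_k=0$ whenever $b_k=0$. An inequality $\prod s_k^{e_k}\le C\operatorname{vol}$ holds for all metrics if and only if $e\in\operatorname{conv}\mathcal T(M)$. In particular, the stable systolic category of $M$ equals its rational cup-length.

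**Theorem 5.** Let $n=4$ and $b=b_2(M)\ge1$. If the intersection form is definite, then $\mathrm{SR}_2(M)=2$. If it is indefinite, then
$$cb\le\mathrm{SR}_2(M)\le2b$$
for an absolute constant $c>0$.

The last theorem uses four constants:

* $W(n,p)=\max|\phi|^2/\|\phi\|^2$ over nonzero $p$-forms on $\mathbb R^n$, where $|\phi|$ is the Euclidean norm;
* the Bergé–Martinet constant $\gamma_b'=\max\lambda_1(L)\lambda_1(L^*)$ over Euclidean lattices of rank $b$, where $\lambda_1$ is the least length of a nonzero vector (maximizers are called *dual-critical*);
* the real Grothendieck constant $K_G<1.79$;
* the Hurwitz–Radon number $\rho(n)$, so that $\rho(n)-1$ is the largest number of anticommuting orthogonal complex structures on $\mathbb R^n$.

**Theorem 6.** Let $2\le p<q$, $p+q=n$ and $b=b_p(M)\ge1$. Then
$$K_G^{-1}W(n,p)\gamma_b'\le \mathrm{SR}_{p,q}(M)\le W(n,p)\gamma_b'.$$
Equality holds on the right if $b=1$. If $p=2$ and $n$ is even, equality holds on the right if and only if $b<\rho(n)$.

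For example, $\mathrm{SR}_{3,4}(S^3\times S^4)=7$. The upper bounds for the systolic ratios above come from known arguments. The new content is the lower bounds and the analysis of equality.

### Method and credit

The upper bounds in §2 and the analysis of equality in §7 adapt Bangert and Katz's treatment of degrees $(1,n-1)$ [BK2]. Norm duality and Hölder's inequality reduce their inequality to a lattice problem, whose extremal models are constant forms on flat tori. Dual-perfection of the optimal lattice then spreads pointwise rigidity from its shortest vectors to all harmonic forms.

Flat tori also appear in our lower bounds in higher degrees. A torus has the wrong cohomology, but we show that only the cup-product numbers of the chosen forms matter. Thus any disjoint union of flat tori with the right numbers can serve as a model for $M$.

The transfer from the model to $M$ uses Babenko's pullback technique [Ba], as developed in [BKSW, Br]. The target spaces in §4 are those used in [Br, DR], following Katz and Suciu. It was suggested in [BKSW] that a singular quotient of $T^8$ might replace their hypothetical $\mathrm{Spin}(7)$-manifold.

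## 2. Bounds from duality

We use the known values [HK]
$$W(n,2)=\lfloor n/2\rfloor,\quad W(6,3)=4,\quad W(7,3)=7,\quad W(8,4)=14.$$
For the last, in any orthonormal basis of $\mathbb R^8$,
$$4|\phi|^2=\sum_{i<j<l}|\phi(e_i,e_j,e_l,\cdot)|^2\le56\|\phi\|^2.\tag{2}$$
The Cayley form is self-dual, has comass 1, and has squared Euclidean norm 14 [HL].

Fix $g$, and let $p+q=n$ with $b_p\ge1$. Give the space of harmonic $p$-forms its $L^2$ inner product. Let $L$ be the lattice of forms with integral periods, and $L^*$ its dual in the same space. Write $\operatorname{mass}$ for the pointwise norm dual to comass.

**Lemma 7** (compare [He, BK1, BK2]). For nonzero $\theta\in L$ and $\theta'\in L^*$,
$$s_q\le\int\operatorname{mass}\theta,\qquad s_p\le\int\operatorname{mass}\theta'.$$
Every $p$-form $\omega$ satisfies $\int\operatorname{mass}\omega\le (W(n,p)\operatorname{vol})^{1/2}\|\omega\|_{L^2}$. Hence
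$$s_ps_q\le W(n,p)\,\lambda_1(L)\lambda_1(L^*)\operatorname{vol}.\tag{3}$$

*Proof.* On closed forms, the functionals $\beta\mapsto\int\theta\wedge\beta$ and $\alpha\mapsto\int\langle\alpha,\theta'\rangle$ define nonzero integral homology classes. The Hodge star preserves comass, so their stable norms are at most the stated integrals. By duality, $\operatorname{mass}\omega\le W(n,p)^{1/2}|\omega|$ pointwise. Now apply Cauchy–Schwarz. ∎

Let $Q$ be a symmetric unimodular form. A *majorant* of $Q$ is a positive definite form $Q(x,Ty)$, where $T$ is a real involution preserving $Q$. In any majorant the lattice has covolume 1, and $T$ maps it isometrically onto its dual. Let $\nu(Q)$ be the supremum of $\lambda_1^2$ over all majorants.

If $n=2k$ with $k$ even, the $L^2$ product is a majorant of the intersection form $Q$, with $T=*$. Thus (3) gives
$$\mathrm{SR}_k(M)\le W(2k,k)\,\nu(Q).\tag{4}$$

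For lower bounds, suppose that classes $a_i$ of degree $k$ satisfy $\|a_i\|_g\le1$. Then a homology class $z$ has stable norm at least $\max_i|a_i(z)|$. This has two consequences.

**(L1)** If the $a_i$ form a basis of the integer lattice, then $s_k\ge1$.

**(L2)** If the $a_i$ form a $\delta$-net in the unit sphere of a Euclidean norm on $H^k(M;\mathbb R)$, then $s_k\ge(1-\delta)\lambda_1$. Here $\lambda_1$ refers to the homology lattice with the dual Euclidean norm.

## 3. Transferring comass bounds

**Proposition 8.** Let $n\ge3$, let $X$ be a connected finite CW complex, and let $u_1,\dots,u_r$ be real cohomology classes of $X$ of positive degrees. Let $N$ be a closed oriented Riemannian $n$-manifold, possibly disconnected. Suppose that maps $f:M\to X$ and $h:N\to X$ satisfy:

1. $f$ is surjective on fundamental groups;
2. $f_*[M]=h_*[N]$ in $H_n(X;\mathbb Z)$;
3. each $h^*u_i$ is represented by a form $\phi_i$ of comass less than 1.

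Then $V(M,f^*u)\le\operatorname{vol}N$.

*Proof.* Triangulate $N$ smoothly. Using simplicial approximation and a simplicial mapping cylinder, we may assume that $X$ is a finite simplicial complex and that $h$ is the inclusion of a subcomplex. Let $Y$ be the $(n-1)$-skeleton of $X$. Since $n\ge3$, we have $\pi_1Y=\pi_1X$.

**Step 1: make $f$ cover $N$ once.** This is Hopf's cancellation argument; compare [Ba, Br].

The complement of the interior of a coordinate disc $D\subset M$ has the homotopy type of a complex of dimension at most $n-1$. So we may assume that $f$ maps it into $Y$. By hypothesis 2, the class of $f|_D$ in $H_n(X,Y)$ is the sum of the oriented $n$-simplices $\sigma$ of $N$. The relative Hurewicz theorem [Hat, Theorem 4.37] gives
$$[f|_D]=\sum_\sigma[\sigma]+\sum_j(\gamma_j\alpha_j-\alpha_j)\quad\text{in }\pi_n(X,Y),$$
with $\gamma_j\in\pi_1Y$ and $\alpha_j\in\pi_n(X,Y)$.

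After a homotopy, $D$ therefore contains the following disjoint pieces:

* for each $\sigma$, an affine simplex that $f$ maps affinely onto $\sigma$;
* for each $j$, two discs representing $\alpha_j$ and $-\alpha_j$ with respect to base points on their boundaries.

The complement $M_0$ in $M$ of their interiors is mapped into $Y$.

The map $\pi_1M_0=\pi_1M\to\pi_1Y$ is onto. Hence the base points of the $j$-th pair of discs can be joined by an arc in $M_0$ whose image is a null-homotopic loop in $Y$. Since $n\ge3$, these arcs can be chosen embedded and disjoint.

The two discs and a thin tube around their arc form a disc representing $\alpha_j-\alpha_j=0$. Deform $f$ on this disc into $Y$, relative to its boundary. Now $f$ maps one simplex affinely onto each $n$-simplex of $N$, and maps everything else into $Y$.

**Step 2: smooth the map.** Embed $X$ in Euclidean space by its barycentric coordinates $(y_v)$, and put $\delta=1/(2n+2)$. Let $Z\subset M$ be the compact set where $f$ has $n+1$ coordinates at least $\delta/2$. The map $f$ is smooth near $Z$. Choose a smooth map $\tilde f$ into the Euclidean space that equals $f$ on $Z$ and differs from $f$ by less than $\delta/2$ in every coordinate.

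Let $\chi$ be smooth, zero on $(-\infty,\delta]$, and strictly increasing on $[\delta,\infty)$. Define
$$\Theta(y)_v=\frac{\chi(y_v)}{\sum_w\chi(y_w)},\qquad F=\Theta\circ\tilde f.$$
Some coordinate of $f(x)$ is at least $2\delta$, so $F$ is defined and smooth.

Let $\sigma_x$ be the smallest closed simplex containing $f(x)$. Near $x$, the coordinates of $\tilde f$ at vertices outside $\sigma_x$ are less than $\delta$. Thus $F$ maps a neighbourhood of $x$ into $\sigma_x$. In particular, $F$ is homotopic to $f$ in $X$ along straight segments.

Let $O$ be the open set where $dF$ has rank $n$. If $x\in O$, then $\sigma_x$ is an $n$-simplex of $N$ and $F(x)$ lies in its interior. So $n+1$ coordinates of $\tilde f(x)$ exceed $\delta$. It follows that $x\in Z$ and $\tilde f(x)=f(x)$.

The map $\Theta$ is injective on the points of a simplex whose coordinates all exceed $\delta$. Indeed, suppose $\chi(y_v)=c\chi(y'_v)$ for all its vertices. Strict monotonicity and $\sum y_v=\sum y_v'=1$ force $c=1$ and $y=y'$. Hence $F|_O$ is an injective local diffeomorphism into $N$.

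Let $\varrho_0$ be the density $|F^*d\mathrm{vol}_N|$ on $O$, extended by zero. Near any $x$ it is either zero or the absolute value of the pullback of the volume form of $\sigma_x$. So $\varrho_0$ is continuous, and
$$\int_M\varrho_0\le\operatorname{vol}N.$$

**Step 3: choose the forms.** A piecewise smooth form on $X$ is a compatible family of smooth forms on its closed simplices. Such forms compute real cohomology, and they extend from subcomplexes [Su, §7].

Choose a closed piecewise smooth form $\eta_i$ representing $u_i$. Write $\eta_i|_N-\phi_i=d\beta_i$, extend $\beta_i$ to $X$, and subtract $d\beta_i$ from $\eta_i$. Now $\eta_i|_N=\phi_i$.

Since $F$ is locally a smooth map into a single closed simplex, $\omega_i=F^*\eta_i$ is a smooth closed form. It represents $f^*u_i$.

**Step 4: choose the metric.** Fix a continuous density $\varrho>\varrho_0$. At every $x\in M$ there is an inner product whose volume density is less than $\varrho(x)$ and in which every $\omega_i(x)$ has comass less than 1.

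For $x\in O$, pull back the metric of $N$. For $x\notin O$, choose $0\ne w\in\ker dF_x$. Contraction with $w$ annihilates every $\omega_i(x)$. Take a sufficiently large inner product on a complementary hyperplane, and declare $w$ orthogonal to it and sufficiently short.

Both conditions are open. So there are a fine smooth triangulation of $M$, with $n$-simplices $\Delta_j$, and smooth metrics $g_j$ on $M$, such that $g_j$ satisfies both conditions on $\Delta_j$. Choose smooth functions $\psi_j:M\to[0,1]$ equal to 1 on $\Delta_j$ and supported within distance $\varepsilon$ of it. Set $g=\sum\psi_jg_j$.

On $\Delta_j$ we have $g\ge g_j$, so every $\omega_i$ has $g$-comass less than 1. Moreover $g\le\sum g_j$, and $g\to g_j$ on the interior of $\Delta_j$ as $\varepsilon\to0$. Dominated convergence gives $\lim\operatorname{vol}g\le\int\varrho$. Finally, let $\varrho$ decrease to $\varrho_0$. ∎

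## 4. Proofs of Theorems 2 and 4

For odd $k$ let $X_k=S^k$. For even $k$ let $X_k$ be the James reduced product $J(S^k)\simeq\Omega S^{k+1}$. It has one cell in each dimension $jk$, and that cell carries the image of the fundamental class under the quotient map $(S^k)^j\to J(S^k)$ [Hat, §§3.2, 4.J]. We need two standard facts.

**(T1)** Given a finite complex $P$ and $c\in H^k(P;\mathbb Q)$, some map $P\to X_k$ pulls the generator back to a nonzero rational multiple of $c$.

For odd $k$ this is a theorem of Serre [Se, Ch. V]. For even $k$, apply that theorem to the suspension of $P$ and take the adjoint map.

**(T2)** Let $X=\prod_iX_{k_i}$, with generators $\iota_i\in H^{k_i}(X)$. The group $H_n(X;\mathbb Z)$ is free, with a basis indexed by the nonzero monomials $x^I$ of degree $n$. The basis element for $I$ is represented by
$$S_I=\prod_i(S^{k_i})^{I_i}\longrightarrow X.$$
On $S_I$, the class $\iota_i$ becomes the sum of the generators of the $I_i$ corresponding spheres. Hence $\langle\iota^{I'},[S_I]\rangle\ne0$ exactly when $I'=I$. In particular, a class in $H_n(X;\mathbb Z)$ is determined by its pairings with the monomials $\iota^I$.

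When applying Proposition 8, we replace $X$ by its finite $(n+1)$-skeleton.

### Proof of Theorem 2

The set $B$ is compact and convex. Reflecting $\mathbb R^n$ shows that $B=-B$.

Given a nonzero monomial $x^I$ of degree $n$, split the coordinates into blocks, with $I_i$ blocks of size $k_i$ assigned to the index $i$. Let $\phi_i$ be a small multiple of the sum of the volume forms of its blocks. Then $\mu_\phi$ is nonzero on $x^I$ and vanishes on all other monomials. So $B$ spans $\mathcal A^*$ and is the unit ball of a norm.

*Lower bound.* Suppose $\|a_i\|_g\le1$ for all $i$. After enlarging $g$ by a factor arbitrarily close to 1, there are representatives $\omega_i$ of comass at most 1. Reading them in oriented orthonormal frames gives
$$\mu_a=\int_M\mu_{\omega(x)}\,d\mathrm{vol}\in(\operatorname{vol}g)\,B.$$
Thus $V(M,a)\ge\|\mu_a\|_B$.

*Upper bound for rational classes.* Fix a rational number $v>\|\mu_a\|_B$. Consider the tuples $\phi$ with rational coefficients and all comasses less than 1. The convex hull of their functionals is dense in $B$, so it contains the interior point $\mu_a/v$.

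Write this point as a convex combination of affinely independent such functionals. All the points involved are rational, so the weights are rational too. We obtain
$$\mu_a=\sum_jv_j\mu_{\phi^j},\qquad v_j\in\mathbb Q_{>0},\qquad\sum_jv_j=v.$$

Let $N$ be the disjoint union of the flat tori $\mathbb R^n/(v_j\mathbb Z\times\mathbb Z^{n-1})$, and put the constant forms $\phi^j_i$ on the $j$-th torus. They define rational classes $c_i\in H^{k_i}(N)$ with $\mu_c=\mu_a$. Also $\operatorname{vol}N=v$.

Apply (T1) to each class $(a_i,c_i)$ on $M\sqcup N$. This gives maps $f:M\to X$ and $h:N\to X$, and nonzero multiples $u_i$ of $\iota_i$, such that $f^*u_i=a_i$ and $h^*u_i=c_i$. By (T2), $f_*[M]=h_*[N]$. The space $X$ is simply connected because all $k_i\ge2$. Proposition 8 now gives $V(M,a)\le v$.

*Upper bound for real classes.* Write each $a_i$ as a convex combination of $b_{k_i}+1$ nearby rational classes $a_{ij}$, and let $a'=(a_{ij})$. Let $B'$ be the body associated with this longer tuple. Then
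$$V(M,a)\le V(M,a')=\|\mu_{a'}\|_{B'}.$$
As $a_{ij}\to a_i$, the right side tends to $\|\mu_{\hat a}\|_{B'}$, where $\hat a_{ij}=a_i$. The dual of the substitution $x_{ij}\mapsto x_i$ sends $\mu_a$ to $\mu_{\hat a}$ and maps $B$ into $B'$. So this limit is at most $\|\mu_a\|_B$. ∎

### Proof of Theorem 4

For $n\le2$, the first assertion follows by rescaling a fixed metric. Assume $n\ge3$.

Let the $a_i$ run through bases of the integer cohomology lattices in degrees $1,\dots,n$. By (T1), there are a map $f:M\to X$ and nonzero rationals $c_i$ with $f^*(c_i\iota_i)=a_i$. In degree one, use the classifying maps to $S^1$, so that $c_i=1$. Then $f$ is surjective onto $\pi_1X=\mathbb Z^{b_1}$.

Write $f_*[M]=\sum m_I[S_I]$. By (T2), $m_I\ne0$ exactly when $a^I\ne0$. Let $N$ consist of $|m_I|$ copies of each $S_I$, oriented according to the sign of $m_I$.

Fix $R>n\max|c_i|$. Give every $k$-sphere factor the round metric of volume $Rt_k$, and give $N$ the product metrics. The pullback of $u_i=t_{k_i}c_i\iota_i$ to $N$ has a representative of comass at most $n|c_i|/R<1$. Moreover,
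$$\operatorname{vol}N=\sum_I|m_I|\prod_i(Rt_{k_i})^{I_i}\le C'(M)\max_{d\in\mathcal T(M)}\prod_kt_k^{d_k}.$$
Proposition 8 gives a metric of volume at most $2\operatorname{vol}N$ with $\|a_i\|_g\le1/t_{k_i}$. As in (L1), $s_k\ge t_k$ for all $k$.

If $e\in\operatorname{conv}\mathcal T(M)$, the inequality $\prod s_k^{e_k}\le C\operatorname{vol}$ is a weighted geometric mean of Gromov's inequalities (1). Otherwise, choose $y\in\mathbb R^n$ with $y\cdot e>\max_{d\in\mathcal T(M)}y\cdot d$. Taking $t_k=t^{y_k}$ and letting $t\to\infty$ violates the inequality for every $C$.

Finally, Poincaré duality shows that $\max_{d\in\mathcal T(M)}\sum d_k$ is the rational cup-length. This is also the maximum of $\sum e_k$ over the convex hull, which proves the last assertion. ∎

## 5. Exact constants

### Proof of Corollary 3

For (b), the space $\mathcal A$ is spanned by $x^m$. So $B=[-w,w]$, where $w$ is the stated maximum. Since $s_k=1/\|a\|_g$, we have $\mathrm{SR}_k(M)=1/V(M,a)$. Theorem 2 gives the formula.

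Next consider $S^k\times S^k$ with $k=2$ or $4$, and put $W=W(2k,k)$. The intersection form is the hyperbolic plane $U$, with quadratic form $2xy$. Its majorants are $x^2/t+ty^2$ for $t>0$. Thus $\nu(U)=1$, and (4) gives $\mathrm{SR}_k\le W$.

Let $\Phi$ be the Kähler form if $k=2$ and the Cayley form if $k=4$, so that $*(\Phi^2)=W$. Let $\bar\Phi$ be its pullback by a reflection. On the monomials $(x_1^2,x_1x_2,x_2^2)$, the tuples $(\Phi,\Phi)$ and $(\bar\Phi,-\bar\Phi)$ take the values
$$(W,W,W)\quad\text{and}\quad(-W,W,-W).$$
Their average is $W\mu_a$, where $a$ is the standard basis of $H^k$. So $V\le1/W$, and (L1) gives $\mathrm{SR}_k\ge W$.

For $S^3\times S^3$, inequality (3) gives the upper bound $4\gamma_2'=8/\sqrt3$. For the lower bound, let $\Omega=dz_1\wedge dz_2\wedge dz_3$. Every form $\operatorname{Re}(e^{it}\Omega)$ has comass 1 [HL], and $*(\operatorname{Re}\Omega\wedge\operatorname{Im}\Omega)=\pm4$.

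Give $H^3$ a Euclidean norm in which its lattice is hexagonal of covolume 1. The dual lattice then has $\lambda_1^2=2/\sqrt3$. Map an orthonormal basis of $H^3$ to $(\operatorname{Re}\Omega,\pm\operatorname{Im}\Omega)$ and extend linearly. With the appropriate sign, any tuple $a$ of unit vectors goes to a tuple $\phi$ of comass-one forms with $\mu_\phi=4\mu_a$. So $V\le1/4$, and (L2) gives $\mathrm{SR}_3\ge8/\sqrt3$. ∎

### Proof of Theorem 1

By (2), $*(\phi^2)\le|\phi|^2\le14\|\phi\|^2$, with equality for the Cayley form. Corollary 3(b) gives the value 14 for both manifolds.

Suppose a smooth metric attains it. Scale the metric so that the generator $a$ has $\|a\|_g=1$. Then $\operatorname{vol}g=1/14$. Let $\omega$ be the harmonic representative of $a$, and let $\omega_j$ be representatives with comass tending to 1. We have
$$1=\int\omega\wedge\omega\le\|\omega\|_{L^2}^2\le\|\omega_j\|_{L^2}^2\le1+o(1).$$
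Since $\omega_j-\omega$ is orthogonal to $\omega$, it follows that $\omega_j\to\omega$ in $L^2$. Hence $\omega$ has comass at most 1 everywhere. As $\int|\omega|^2=14\operatorname{vol}g$, we get $|\omega|^2\equiv14$.

Equality in (2) now says that $|\omega(u,v,w,\cdot)|=1$ for every orthonormal triple. So $\omega$ defines a three-fold vector cross product. By the classification of these products [BG], one of $\pm\omega$ defines a $\mathrm{Spin}(7)$-structure. It is torsion-free because $d\omega=0$ [Fer].

A closed simply connected 8-manifold with such a structure is spin and has $\hat A\in\{1,2,3,4\}$ [J, §10.6]. But $\mathbb{CP}^4$ is not spin. And $\hat A(\mathbb{HP}^2)=0$ by the Lichnerowicz theorem, since $\mathbb{HP}^2$ admits positive scalar curvature. ∎

## 6. Four-manifolds

We use Grothendieck's inequality in its dual form [P]. For finite families of unit vectors $v_i,w_j$ in a Euclidean space, there are jointly distributed random signs $\xi_i,\zeta_j$ such that
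$$\langle v_i,w_j\rangle=K_G\,\mathbb E[\xi_i\zeta_j].\tag{5}$$

**Proposition 9.** If $M^4$ has intersection form $Q$ of positive rank, then
$$2\nu(Q)/K_G\le\mathrm{SR}_2(M)\le2\nu(Q).$$

*Proof.* The upper bound is (4). For the lower bound, fix a majorant with involution $T$, and a finite $\delta$-net $(a_i)$ in its unit sphere. Apply (5) to $Q(a_i,a_j)=\langle a_i,Ta_j\rangle$. The forms
$$\phi_i=\xi_i\,dx_1\wedge dx_2+\zeta_i\,dx_3\wedge dx_4$$
have comass 1, and $*(\phi_i\wedge\phi_j)=\xi_i\zeta_j+\xi_j\zeta_i$. Since $Q$ is symmetric, $\mu_a=\frac{K_G}2\mathbb E[\mu_\phi]$. Theorem 2 gives $V(M,a)\le K_G/2$.

The homology and cohomology lattices are isometric, so (L2) yields $\mathrm{SR}_2\ge2(1-\delta)^2\lambda_1^2/K_G$. Let $\delta\to0$ and take the supremum over majorants. ∎

**Lemma 10.** There is $c>0$ such that every indefinite unimodular form $Q$ of rank $b$ satisfies $\nu(Q)\ge cb$.

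*Proof.* **Adding a hyperbolic plane.** Suppose that a unimodular lattice $(\Lambda,Q_0)$ of rank $d$ has a majorant $|\cdot|^2$ with $\lambda_1^2\ge t$, where $0<t\le d/20$. We show that $\Lambda\oplus U$ also has a majorant with $\lambda_1^2\ge t$.

Choose $z$ uniformly in the unit-volume torus $(\Lambda\otimes\mathbb R)/\Lambda$. For each integer $j\ne0$, the point $jz$ is uniform too. A $d$-ball of radius $\sqrt t$ has volume at most $(2\pi et/d)^{d/2}$. So the probability that $\operatorname{dist}(jz,\Lambda)^2<t$ for some integer $0<j<t$ is at most
$$\frac d{20}\Big(\frac{\pi e}{10}\Big)^{d/2}<1.$$
Fix $z\in\Lambda\otimes\mathbb R$ for which this does not happen.

The linear map
$$(v,j,l)\mapsto(v+jz,\ j,\ l'),\qquad l'=l-Q_0(v,z)-\tfrac j2Q_0(z,z),$$
preserves the form $Q_0(v,v)+2jl$. Hence
$$|v+jz|^2+j^2/t+t\,l'^2$$
is a majorant of $\Lambda\oplus U$. It is at least $t$ on every nonzero lattice vector:

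* if $|j|\ge t$, use the second term;
* if $0<|j|<t$, or if $j=0$ and $v\ne0$, use the first term;
* if $j=0$ and $v=0$, use the third term.

This step can be iterated with the same $t$, since the rank only increases.

**Odd forms.** As in [Ka], we use the Conway–Thompson theorem [MH, II.9.5]. It gives a constant $c_0\in(0,1/20]$ and, for every $d\ge1$, an odd positive definite unimodular lattice $C_d$ of rank $d$ with $\lambda_1^2\ge c_0d$.

After changing sign if necessary, $Q$ has signature $(p,q)$ with $p\ge q\ge1$. By the classification of indefinite unimodular forms [MH, Ch. II], $Q\cong C_p\oplus(-C_q)$. If $p>q$, then also $Q\cong C_{p-q}\oplus U^{q}$. Therefore
$$\nu(Q)\ge c_0\max(q,p-q)\ge c_0b/3.$$

**Even forms.** By the same classification, the lattice is $\Lambda=\Lambda_0\oplus U$. Let $e,f$ be the standard basis of $U$. The lattice
$$\Lambda'=\Lambda_0\oplus\mathbb Z(e+f/2)\oplus\mathbb Z(e-f/2)$$
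is odd, indefinite and unimodular, and it contains $2\Lambda$. So $\nu(Q)\ge c_0b/12$. ∎

### Proof of Theorem 5

Minkowski's theorem gives $\nu(Q)\le b$. So the indefinite case follows from Proposition 9 and Lemma 10.

In the definite case, orient $M$ so that $Q$ is positive. Donaldson's diagonalization theorem, which holds for any fundamental group [D], gives an integral basis with $Q(a_i,a_j)=\delta_{ij}$. Thus $\nu(Q)=1$ and $\mathrm{SR}_2\le2$.

Let $\phi_i=\xi_i(dx_1\wedge dx_2+dx_3\wedge dx_4)$, with independent uniform signs $\xi_i$. Then $\mathbb E[\mu_\phi]=2\mu_a$. So $V(M,a)\le1/2$, and (L1) gives $\mathrm{SR}_2\ge2$. ∎

By (3), for indefinite forms the supremum of the squared conformal systole $\lambda_1(L)^2$ is also at least a constant times $b_2$. This answers [Ka, Question 1.4].

## 7. Proof of Theorem 6

Put $W=W(n,p)$. The upper bound is (3).

**Lower bounds.** Identify $H^p$ with $\mathbb R^b$ so that its integer lattice $L$ is dual-critical. Identify $H^q$ with $\mathbb R^b$ so that the cup pairing is the scalar product. A finite $\delta$-net $(v_i)$ in the unit sphere then gives classes $a_i\in H^p$ and $c_i\in H^q$.

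Suppose there are random constant forms $\phi_i,\psi_j$, of degrees $p,q$ and comass at most 1, such that
$$\langle v_i,v_j\rangle=\kappa\,\mathbb E[*(\phi_i\wedge\psi_j)].\tag{6}$$
Denote the corresponding algebra generators by $x_i$ and $y_j$. Since $q>n/2$, every monomial of degree $n$ is either some $x_iy_j$ or a monomial in the $x_i$ alone.

Let $R$ be a reflection of $\mathbb R^n$. With probability $1/2$, replace $(\phi,\psi)$ by $(R^*\phi,-R^*\psi)$. This preserves (6) and makes the expected value of every monomial in the $x_i$ alone vanish. Hence
$$\mu_{(\varepsilon a,\,\varepsilon^{-1}c)}\longrightarrow\kappa\,\mathbb E[\mu_{(\phi,\psi)}]\qquad(\varepsilon\to0).$$
Theorem 2 and (L2) give metrics with
$$\operatorname{vol}\le\kappa+o(1),\qquad s_p\ge\varepsilon(1-\delta)\lambda_1(L^*),\qquad s_q\ge\varepsilon^{-1}(1-\delta)\lambda_1(L).$$
So if (6) holds with the same $\kappa$ for all nets, then $\mathrm{SR}_{p,q}\ge\gamma_b'/\kappa$.

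Choose a $p$-form $\Phi$ of comass 1 with $|\Phi|^2=W$. We obtain (6) in three ways.

* In general, use (5) with $\phi_i=\xi_i\Phi$ and $\psi_j=\zeta_j*\Phi$. This gives $\kappa=K_G/W$.
* If $b=1$, then $v_i=\pm1$. Take $\phi_i=v_i\Phi$ and $\psi_i=*\phi_i$. This gives $\kappa=1/W$.
* If $p=2$, $n$ is even and $b<\rho(n)$, choose anticommuting orthogonal complex structures $J_1,\dots,J_b$. Let $\phi_i$ be the Kähler form of $\sum_l(v_i)_lJ_l$, and let $\psi_i=*\phi_i$. Then $\langle\phi_i,\phi_j\rangle=\frac n2\langle v_i,v_j\rangle$, so $\kappa=2/n=1/W$.

**Necessity of $b<\rho(n)$.** Let $p=2$ and let $n$ be even. We adapt the dual-perfection argument of [BK2]. It rests on a theorem of Bergé and Martinet [BM]: if $L\subset\mathbb R^b$ is dual-critical, then the tensors $v\otimes v$, with $v$ a shortest vector of $L$ or of $L^*$, span $\operatorname{Sym}^2\mathbb R^b$.

Suppose that unit-volume metrics $g_j$ satisfy $s_2s_{n-2}\to\frac n2\gamma'_b$. Identify the $g_j$-harmonic 2-forms isometrically with $\mathbb R^b$. Write $\theta_j(w)$ for the form corresponding to $w$, and $L_j$ for the integral lattice.

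By (3), $\lambda_1(L_j)\lambda_1(L_j^*)\to\gamma_b'$. Rescale each $L_j$ to have $\lambda_1=1$. The minima of the rescaled lattices and of their duals are bounded below. By Mahler's compactness theorem, a subsequence converges to a lattice $L$, which is dual-critical.

Let $v,v'$ be unit vectors in the directions of shortest vectors of $L,L^*$. They are limits of directions of vectors of $L_j,L_j^*$ whose lengths have product tending to $\gamma_b'$. By Lemma 7, the seminorm $w\mapsto\int\operatorname{mass}\theta_j(w)$ is at most $\sqrt{n/2}\,|w|$, so it is uniformly Lipschitz. The first part of Lemma 7 therefore gives
$$\liminf_j\Big(\int\operatorname{mass}\theta_j(v)\Big)\Big(\int\operatorname{mass}\theta_j(v')\Big)\ge\frac n2.$$
Each factor is at most $\sqrt{n/2}$, so each tends to $\sqrt{n/2}$.

At each point, let $\ell_1,\dots,\ell_{n/2}\ge0$ be the coefficients of $\theta_j(v)$ in its orthogonal normal form. Its mass is $\sum\ell_i$, and $\int\sum\ell_i^2=1$. Thus
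$$\int\sum_i\big(\ell_i-\sqrt{2/n}\big)^2=2-2\sqrt{2/n}\int\operatorname{mass}\theta_j(v)\longrightarrow0.$$
Let $A_j(w)$ be the skew endomorphism field of $\theta_j(w)$, and put
$$E_j(w)=A_j(w)^2+\tfrac2n|w|^2\,\mathrm{Id}.$$
The eigenvalues of $E_j(v)$ are $2/n-\ell_i^2$. By Cauchy–Schwarz, $\int|E_j(v)|\to0$. The same holds for $v'$.

Now $E_j(w)$ is a linear function of $w\otimes w$. The Bergé–Martinet theorem therefore gives
$$\int\sup_{|w|=1}|E_j(w)|\longrightarrow0.$$
Choose points of $M$ at which the integrands tend to zero, and orthonormal frames at those points. The resulting linear maps $A_j$ are bounded. A subsequence converges to a linear map $A$ from $\mathbb R^b$ to the skew $n\times n$ matrices with $A(w)^2=-\frac2n|w|^2\,\mathrm{Id}$.

The values of $\sqrt{n/2}\,A$ on an orthonormal basis are $b$ anticommuting orthogonal complex structures. Hence $b<\rho(n)$. ∎
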